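\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Av}{Av}
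\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\SL}{SL}

\title[Borcherds products over function fields]{Borcherds products over function fields:\\ the lift and its converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Borcherds products on moduli spaces of orthogonal shtukas with one leg, over any global function field of odd characteristic. They are explicit finite products of determinants that we call \emph{adelic theta constants}. For quadratic spaces of rank at least $9$ we prove the converse theorem at every level. This determines all linear relations among Heegner divisors: their span in the Picard group is the space of $\SL_2(F)$-coinvariants of the Weil representation.
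\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Modular forms with known zeros have long been built from theta constants. A classical example is the product of the ten even theta constants in genus two, which vanishes exactly on products of elliptic curves. Borcherds \cite{Bo98} placed such examples in a general theory. His lift produces meromorphic modular forms on orthogonal Shimura varieties whose divisors are combinations of \emph{Heegner divisors}. A given combination is obtained in this way as soon as the corresponding combination of Fourier coefficients vanishes on a certain space of modular forms for $\SL_2$ \cite{Bo99}. Bruinier's \emph{converse theorem} \cite{Br02,Br14} says, under hypotheses on the lattice, that Heegner divisors satisfy no other relations.

Over function fields, Shimura varieties are replaced by moduli spaces of shtukas. These also carry Heegner divisors, but there has been no Borcherds lift (see \cite[\S1.2.2]{FYZ}), and so no converse theorem. In this paper we supply both.

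\subsection{Formulation of the results}
Let $X$ be a smooth projective geometrically connected curve over a finite field $k$ of odd order $q$, with function field $F$ and ad\`ele ring $\A$. Let $(\VV,Q)$ be an incoherent quadratic space over $\A$ of rank $n\geq 3$, with values in differentials (\S\ref{ss:notation}). Let $K\subset\Or(\VV)$ be any compact open subgroup. The statements involve the following objects.
\begin{itemize}
\item The moduli stack $\Sh_K$ of orthogonal shtukas with one generic leg. It is smooth of dimension $n-2$ over $F$ and has a Hodge line bundle $\omega$. A \emph{meromorphic modular form of weight $e$} is a rational section of $\omega^e$ that is nonzero on every component.
\item The Heegner divisors $Z(a,\varphi)$ on $\Sh_K$, indexed by a rational differential $a$ and a Schwartz function $\varphi\in\cS(\VV)^K$.
\item The Weil representation of $\SL_2(F)$ on $\cS(\VV)$. An \emph{automorphic functional} is an invariant linear form $f$ on $\cS(\VV)$. It attaches to $\varphi$ the automorphic function $g\mapsto f(g\varphi)$ on the metaplectic group, and we write $f_a(\varphi)$ for the $a$-th Fourier coefficient of this function at $g=1$.
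\item The \emph{theta constants} $\Theta_\Lambda$, indexed by the compact open $k$-subspaces $\Lambda\subset\VV$ of volume $1$. They are holomorphic modular forms of weight $2$. The product of the $\Theta_\Lambda$ over a $K$-orbit has level $K$, and a \emph{theta product} is a Laurent monomial in these orbit products.
\end{itemize}

\begin{thm}\label{thm:main}
Let $a_1,\dots,a_s$ be rational differentials, and let $\varphi_1,\dots,\varphi_s\in\cS(\VV)^K$ be $\Q$-valued. Put
\[
D=\sum_i Z(a_i,\varphi_i),\qquad e=\sum_{i:\,a_i=0}\varphi_i(0).
\]
Consider the following conditions.
\begin{enumerate}
\item We have $\sum_i f_{a_i}(\varphi_i)=0$ for every automorphic functional $f$.
\item For some $N\geq1$, there is a theta product of weight $Ne$ with divisor $ND$.
\item For some $N\geq1$, there is a meromorphic modular form of weight $Ne$ with divisor $ND$.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)$. If $n\geq 9$, the three conditions are equivalent.
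\end{thm}

The implication $(1)\Rightarrow(2)$ is the Borcherds lift; the exponents in the product come from the closed formula \eqref{eq:mu}. The implication $(3)\Rightarrow(1)$ is the converse theorem. To express it in terms of the Picard group, put
\[
[Z](\varphi)=\sum_a [Z(a,\varphi)]-\varphi(0)[\omega]\ \in\ \Pic(\Sh_K)\otimes\CC .
\]

\begin{thm}\label{thm:pic}
The map $[Z]$ factors through the coinvariants $(\cS(\VV)^K)_{\SL_2(F)}$. If $n\geq9$, then
\[
[Z]\colon(\cS(\VV)^K)_{\SL_2(F)}\longrightarrow\Pic(\Sh_K)\otimes\CC
\]
is injective. Equivalently, every automorphic functional restricts on $\cS(\VV)^K$ to $\lambda\circ[Z]$ for some linear form $\lambda$ on $\Pic(\Sh_K)\otimes\CC$.
\end{thm}

\begin{remark}
The stack $\Sh_K$ is in general only locally of finite type, and the results hold on all of it. The converse theorem identifies a power of a form as in (3) with a theta product up to a unit on $\Sh_K$. We do not determine these units, and we do not prove the converse for $n\leq 8$.
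\end{remark}

\subsection{Comparison to earlier work}

\subsubsection{The work of Borcherds and Bruinier}
Over $\Q$, condition (1) is equivalent by Serre duality to the existence of a weakly holomorphic form with prescribed principal part. Borcherds recovers his product from a regularized theta integral of that form. This step needs an archimedean place, so we take condition (1) itself as the input.

The classical converse theorems are tied to the injectivity of the Kudla--Millson lift, a statement about differential forms; see \cite{Br02,Br14}, and \cite{Me25} for a recent refinement. They are formulated for the discriminant kernel of a lattice. Theorem \ref{thm:main} has no condition on the level or on the Schwartz functions.

\subsubsection{The work of Anderson and Ding}
Anderson \cite{An06} attached determinantal functions to Schwartz functions in rank one, and recognized the role of the Fourier transform in their theory. Ding \cite{Di18a,Di18b} constructed modular units on moduli of Drinfeld shtukas by pulling back Schubert divisors from spaces of \emph{toy shtukas}. We use his description of those divisors, Proposition \ref{prop:ding} below. For Drinfeld shtukas, all the divisors that result are horospherical.

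\subsubsection{The work of Feng--Yun--Zhang and Feng--Khan}
For unitary shtukas, \cite{FYZ} and \cite{FK} prove the modularity of generating series of special cycles on truncations of the generic fiber, in cohomology and in Chow groups respectively. Their relations come from a Fourier transform on a finite space of level structures, as ours do. The first assertion of Theorem \ref{thm:pic} is the counterpart of their results for orthogonal shtukas with one leg. Those papers do not exhibit modular forms that realize the relations, and they do not show that the relations are complete.

\subsection{New ingredients}

\subsubsection{Adelic theta constants}
The sections of an orthogonal shtuka with bounded poles form a \emph{Lagrangian} toy shtuka. For a Lagrangian, containing a rational vector is the same as lying in the orthogonal hyperplane, and either condition cuts out a Heegner divisor. A Schubert determinant therefore pulls back to a modular form, and its $(q-1)$-st power $\Theta_\Lambda$ satisfies
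\[
\dv\Theta_\Lambda=Z(\mathbf 1_\Lambda)+Z(\mathbf 1_{\Lambda^\perp}),\qquad\text{where } Z(\varphi)=\sum_aZ(a,\varphi).
\]
This is a Poisson summation formula whose sign is opposite to the usual one. The sign is exactly the Weil index of an incoherent space.

\subsubsection{Density of orbit sums}
For the converse, we intersect with a rational curve in a closed fiber and with its Hecke translates. The degrees are theta series, which unfold as in the stable range of the theta correspondence \cite{Ra84}. The unfolding sees only the invertible matrices inside a space of $2\times2$ matrices. At arbitrary level we must also show that nothing is hidden on the singular matrices. This is the content of Lemma \ref{lem:density}, which allows coefficients in an arbitrary smooth representation.

\subsection{Organization of the paper}
In \S\ref{s:toy} we treat the finite-dimensional model. In \S\ref{s:sht} we define orthogonal shtukas and Heegner divisors, and map them to that model. The lift is constructed in \S\ref{s:lift}. Then \S\ref{s:coinv} contains the representation theory needed for the converse theorem, which is proved in \S\ref{s:converse}.

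\subsection{Notation}\label{ss:notation}

\subsubsection{Notation related to curves}
For a $k$-scheme $S$, we write $\sigma$ for the $q$-Frobenius of $S$ and for the induced endomorphism of $X\times S$. Let $\Omega$ be the canonical bundle of $X$, or its pullback to $X\times S$. Let $\Omega_F\subset\Omega_\A$ be the rational and adelic differentials, and $\Res\colon\Omega_\A\to k$ the sum of the traces of the residues. We fix a nontrivial character of $k$ and let $\psi$ be its composite with $\Res$. For a finite set of places $\Sigma$, a subscript (resp.\ superscript) $\Sigma$ indicates the components in (resp.\ outside) $\Sigma$.

\subsubsection{Notation related to quadratic spaces}
A quadratic space over $\A$ is a finite free $\A$-module with a perfect symmetric form $(\,,)$ valued in $\Omega_\A$, and $Q(y)=\frac12(y,y)$. It is \emph{incoherent} if, after trivializing $\Omega_F$, its determinant lies in $F^\times\A^{\times2}$ and the product of its Hasse invariants is $-1$. The product of its local Weil indices is then $-1$.

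For a compact open $k$-subspace $\Lambda$, let $\Lambda^\perp$ be its annihilator under $\Res(\,,)$. A \emph{lattice} is a compact open submodule over $\prod_v\cO_v$; it is \emph{integral} if $L\subset L^\perp$. Volumes and the Fourier transform $\wh\varphi(y)=\int\varphi(y')\psi((y,y'))\,dy'$ refer to the self-dual measure.

We write $\cS(Y)$ for the locally constant compactly supported functions $Y\to\CC$, and $\cW_G$ for the coinvariants of a representation $\cW$ of a group $G$.

\section{Toy shtukas}\label{s:toy}

The results of this section are due to Ding \cite{Di18a}. We include proofs, since they are short and the exact multiplicities matter.

\subsection{The moduli space}
Let $V$ be a $k$-vector space of dimension $N$. Let $\cT=\cT(V,r)$ be the locally closed subscheme of the Grassmannian parametrizing rank $r$ subbundles $U\subset V\otimes\cO_S$ such that the image of $\sigma^*U\to(V\otimes\cO_S)/U$ is a line subbundle. Then
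\[
U^\flat=U\cap\sigma^*U\qquad\text{and}\qquad U^\sharp=U+\sigma^*U
\]
are subbundles of ranks $r-1$ and $r+1$. For a line $J\subset V$ and a hyperplane $B\subset V$, let $\cT_J$ and $\cT^B$ be the closed subschemes where $J\subset U$ and $U\subset B$, respectively.

\begin{lemma}\label{lem:toy}
\begin{enumerate}
\item The scheme $\cT$ is empty or smooth of pure dimension $N-1$. Its tangent space at $U$ is $\{\alpha\in\Hom(U,V/U):\alpha(U^\flat)\subset U^\sharp/U\}$.
\item For $k$-subspaces $A\subset B\subset V$, the subscheme where $A\subset U\subset B$ is empty or smooth of pure codimension $\dim A+\dim V/B$.
\item The normal bundle of the divisor $\cT_J$ is isomorphic to $\sigma^*U/U^\flat$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a square-zero thickening, $\sigma^*U$ does not depend on the chosen lift of $U$. So deforming a point of $\cT$ amounts to deforming a subspace that meets a \emph{fixed} $r$-dimensional subspace in codimension exactly one. Such subspaces form a smooth variety of dimension $(r-1)+(N-r)$, with the stated tangent space. This proves (1). Part (2) follows, because the subscheme in question is $\cT(B/A,r-\dim A)$.

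For (3), let $\xi$ span $J$. Then $\cT_J$ is the zero scheme of the section $\xi$ of $(V\otimes\cO)/U$. Along $\cT_J$ we have $\xi\in U^\flat$, so the derivative $\alpha\mapsto\alpha(\xi)$ has image $U^\sharp/U\cong\sigma^*U/U^\flat$.
\end{proof}

\subsection{Schubert divisors}
For a $k$-subspace $W\subset V$ of dimension $N-r$, let $\Delta_W$ be the determinant of $U\to(V/W)\otimes\cO_\cT$.

\begin{prop}[{Ding \cite[\S4]{Di18a}}]\label{prop:ding}
We have
\[
\dv\Delta_W=\sum_{J\subset W}\cT_J+\sum_{B\supset W}\cT^B,
\]
where $J$ runs over lines and $B$ over hyperplanes of $V$.
\end{prop}

\begin{proof}
The section $\Delta_W$ vanishes at a geometric point exactly when $I:=U\cap W$ is nonzero, or equivalently $U+W\neq V$. In particular it vanishes on the right side.

Conversely, suppose $I\ne0$. If $\sigma^*I=I$, then $I$ is defined over $k$, and the point lies on some $\cT_J$ with $J\subset W$. Otherwise $\sigma^*I\not\subset U$, so $U^\sharp=U+\sigma^*I\subset U+W$. Now observe that
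\begin{equation}\label{eq:stable}
U^\sharp\subset U+W\quad\Longrightarrow\quad U+W\text{ is $\sigma$-stable, hence defined over }k.
\end{equation}
So in this case the point lies on some $\cT^B$ with $B\supset W$. The two sides therefore have the same support.

By Lemma \ref{lem:toy}(2) the right side is reduced. It remains to show that $\Delta_W$ vanishes to order one at each of its generic points. Passing to annihilators in $V^*$ exchanges the two sums, so it suffices to consider a generic point of $\cT_J$, where $J=k\xi\subset W$. By Lemma \ref{lem:toy}(2), $U$ then contains no other rational line and lies in no rational hyperplane. The preceding paragraph gives $I=J$, and \eqref{eq:stable} gives $U^\sharp\not\subset U+W$. Since $I$ is a line, the derivative of $\Delta_W$ in the direction $\alpha$ is a nonzero multiple of $\alpha(\xi)\bmod(U+W)$. As $\alpha(\xi)$ ranges over $U^\sharp/U$, this is not identically zero.
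\end{proof}

\section{Orthogonal shtukas}\label{s:sht}

In this section we define the moduli stacks and their Heegner divisors. We work over an open part of $X$ and not only over $F$, because the converse theorem uses a closed fiber.

Choose a $K$-stable integral lattice $L\subset\VV$. Choose a nonempty finite set of places $\Sigma$ such that $L_v$ is self-dual for $v\notin\Sigma$ and $K=K_\Sigma\times\prod_{v\notin\Sigma}\Or(L_v)$. Put $X^\circ=X-\Sigma$.

\subsection{Definitions}

\begin{defn}
An \emph{orthogonal shtuka} over a $k$-scheme $S$ consists of:
\begin{itemize}
\item a \emph{leg} $x\colon S\to X^\circ$, with graph $\Gamma_x$;
\item a rank $n$ vector bundle $M$ on $X\times S$, with a symmetric form $M\times M\to\Omega$ that is perfect over $X^\circ\times S$;
\item injections of vector bundles $M\hookleftarrow M^\flat\hookrightarrow M':=\sigma^*M$ that induce the same form on $M^\flat$, and whose cokernels are line bundles on $\Gamma_x$.
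\end{itemize}
We require that $M\neq M'$ inside $M^\flat(\Gamma_x)$ at every geometric point of $S$. The \emph{Hodge bundle} is the line bundle $\omega=M/M^\flat$ on $S$.
\end{defn}

Let $M^\sharp$ be the bundle that equals $M$ away from $\Gamma_x$, and is dual to $M^\flat$ over $X^\circ\times S$. The last requirement says that $M^\sharp/M^\flat=M/M^\flat\oplus M'/M^\flat$. The form, followed by the residue along $\Gamma_x$, makes this a hyperbolic plane in which both summands are isotropic. Hence
\begin{equation}\label{eq:dual}
M'/M^\flat\cong\omega^{-1}.
\end{equation}

Thus $M$ is a Kneser neighbor of $M'$. It determines the isotropic line subbundle $\ell=M^\sharp(-\Gamma_x)/M'(-\Gamma_x)$ of $M'|_{\Gamma_x}$. Conversely, any isotropic line subbundle $\ell$ determines a neighbor. Namely, $M^\flat$ consists of the sections of $M'$ orthogonal to $\ell$ along $\Gamma_x$, and $M/M^\flat$ is the isotropic line in $M^\sharp/M^\flat$ other than $M'/M^\flat$.

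\subsubsection{Tate modules and modifications}\label{sss:tate}
If the leg avoids a place $v$, then $M/\mathfrak m_v^jM$ is identified with its Frobenius pullback. By Lang's theorem it has the form $T_{v,j}\otimes_k\cO_S$ for a finite \'etale sheaf $T_{v,j}$. The limit $T_v(M)$ is a local system of quadratic $\cO_v$-lattices.

A \emph{framing} of $M$ is an isometry $L_\Sigma\cong T_\Sigma(M)$. Given a framing and a lattice $P\subset\VV_\Sigma$, we may modify $M$ along $\Sigma$ to obtain a bundle $M_P$ with Tate module $P$. For $P_-\subset P_+$ we have
\[
M_{P_+}/M_{P_-}=(P_+/P_-)\otimes_k\cO_S .
\]
For $h\in\Or(\VV_\Sigma)$, the \emph{Hecke translate} of $M$ by $h$ is the shtuka $M_{hL_\Sigma}$, framed by $h$. It agrees with $M$ over $X^\circ$.

\subsection{The moduli stack}\label{ss:moduli}
A \emph{level structure} on $M$ is a section of $\Isom(L_\Sigma,T_\Sigma(M))/K_\Sigma$, where $\Isom$ denotes the sheaf of isometries.

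\begin{lemma}\label{lem:smooth}
Orthogonal shtukas with level structure form a Deligne--Mumford stack, smooth of relative dimension $n-2$ over $X^\circ$.
\end{lemma}

\begin{proof}
The stack is algebraic and locally of finite type, since it is defined by vector bundles on $X$, maps between them, and a finite \'etale level structure. Let $S\subset\wt S$ be a square-zero thickening of affine schemes, and let $\wt x$ lift the leg. The Frobenius of $\wt S$ factors through $S$. So for any lift $\wt M$ of $M$, the bundle $\sigma^*\wt M$ is the pullback $\wt M'$ of $M$ along $\wt S\to S$. Lifting the shtuka is therefore equivalent to lifting $\ell$ to an isotropic line in $\wt M'|_{\Gamma_{\wt x}}$. This is the deformation problem of a point on a smooth quadric of dimension $n-2$, and it has no infinitesimal automorphisms.
\end{proof}

For $v\notin\Sigma$, the isometry class of $T_v(M)$ is constant on the part of each connected component where it is defined. Let $\Sht_K$ be the union of the components on which $T_v(M)\cong L_v$ for all $v\notin\Sigma$, and let $\Sh_K$ be its generic fiber. Enlarging $\Sigma$ only removes closed fibers from $\Sht_K$. By \S\ref{sss:tate}, the choice of $L_\Sigma$ does not matter.

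\begin{remark}\label{rem:onev}
It is enough to check $T_v(M)\cong L_v$ for all but one $v\notin\Sigma$. Indeed, a self-dual lattice is determined by its rank and determinant. At a geometric point, $\det M\cong\sigma^*\det M$ descends to $X$, so the determinants of the $T_v(M)$ come from one class in $F^\times/F^{\times2}$. Two such classes are equal if they agree at almost all places.
\end{remark}

\subsection{The map to toy shtukas}
Let $M$ be a framed shtuka over a quasi-compact $S$. Call a lattice $P_+\subset\VV_\Sigma$ \emph{large} if it contains $P_-:=P_+^\perp$ and $H^1(M_{P_+}(-\Gamma_x))=0$ on every geometric fiber. Every sufficiently big lattice is large. Put
\[
V=P_+/P_-,
\]
with the perfect symmetric pairing $\Res(\,,)$. Let $U$ be the direct image of $M_{P_+}$ on $S$.

\begin{prop}\label{prop:kappa}
The space $V$ has even dimension $2r$, and $U$ is a Lagrangian subbundle of $V\otimes\cO_S$. It defines a map $\kappa\colon S\to\cT(V,r)$, and we have
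\[
U/U^\flat\cong\omega,\qquad\sigma^*U/U^\flat\cong\omega^{-1}.
\]
\end{prop}

\begin{proof}
The bundle $M_{P_-}$ is Serre dual to $M_{P_+}$, so $H^0(M_{P_-}(\Gamma_x))=0$ on fibers. Let $M^?$ be any of $M^\flat,M,M',M^\sharp$. It lies between $M(-\Gamma_x)$ and $M(\Gamma_x)$, so $H^1(M^?_{P_+})$ and $H^0(M^?_{P_-})$ vanish on fibers. We obtain an exact sequence of vector bundles on $S$, compatible with base change:
\[
0\to H^0(M^?_{P_+})\to V\otimes\cO_S\to H^1(M^?_{P_-})\to0 .
\]
For $M^?=M$ the outer terms have the same rank $r$, and $U$ is isotropic by the residue theorem. For $M^?=M'$ the first term is $\sigma^*U$. Finally, the vanishing of $H^1$ identifies $H^0(M^\sharp_{P_+})/H^0(M^\flat_{P_+})$ with $M/M^\flat\oplus M'/M^\flat$. The remaining assertions now follow from \eqref{eq:dual}.
\end{proof}

Only the trivialization of $P_+/P_-$ enters this construction. Taking $P_+$ to be $K_\Sigma$-stable, we may therefore apply it \'etale locally on $\Sht_K$.

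\subsection{Heegner divisors}\label{ss:heegner}
A \emph{special vector} is a section $y$ of $M$ over $X^\circ\times S$ that agrees with $\sigma^*y$ away from $\Gamma_x$. It is automatically a section of $M^\flat$. If $M$ is framed, $y$ has a realization $y_\Sigma\in\VV_\Sigma$. For $0\ne\xi\in V$, put
\[
Z_\xi=\kappa^{-1}(\cT_{k\xi})=\kappa^{-1}(\cT^{\xi^\perp}).
\]
The two subschemes are equal because $U=U^\perp$.

\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item The scheme $Z_\xi$ represents the functor of special vectors $y$ with $y_\Sigma\in\xi+P_-$.
\item If $S$ is \'etale over $\Sht_K$, then $Z_\xi$ is an effective Cartier divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a special vector is a section of $U$ with image $\xi$. Conversely, let $y$ be a section of $U$ with image $\xi$. Then $\sigma^*y$ also has image $\xi$. Since $U^\sharp$ injects into $V\otimes\cO_S$, we get $y=\sigma^*y$.

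(2) The subscheme $Z_\xi$ is locally principal, and $S$ is smooth over $X^\circ$. So it suffices to show that every geometric point $(M,y)$ of $Z_\xi$ with generic leg has a deformation to which $y$ does not lift. Let $E$ be the field of definition of the point.

The divisor of zeros of $y$ in $M$ and that of $\sigma^*y$ in $M'$ agree away from $x$ and have equal degree. So they are equal. This divisor is then $\sigma$-invariant, hence defined over $k$, and it does not contain the generic point $x$. Thus the value $\bar y$ of $\sigma^*y$ in $M'|_x$ is nonzero. It is orthogonal to $\ell$.

Trivialize $\Omega|_x$. Choose isotropic vectors $e_1,e_2\in M'|_x$ with $\ell=Ee_1$ and $(e_1,e_2)=1$, and write $\bar y=ce_1+u_0$ with $u_0\perp e_1,e_2$. For $u\perp e_1,e_2$, the vector
\[
e_1+\epsilon u-\epsilon^2Q(u)e_2
\]
spans an isotropic lift of $\ell$ over $E[\epsilon]/(\epsilon^3)$. Since $q\geq3$, the Frobenius of this ring factors through $E$. As in Lemma \ref{lem:smooth}, we get a deformation $\wt M$ with $\sigma^*\wt M$ constant. A special vector lifting $y$ would be the constant section $\sigma^*y$, and would lie in $\wt M^\flat$. This forces $\epsilon(u_0,u)-\epsilon^2cQ(u)=0$. As $\bar y\neq0$ and $n\geq3$, that fails for a suitable $u$.
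\end{proof}

Let $\varphi\in\cS(\VV_\Sigma)^{K_\Sigma}$. \'Etale locally on $\Sht_K$, choose a large $P_+$ such that $\varphi$ is supported in $P_+$ and invariant under translation by $P_-$. Define
\begin{equation}\label{eq:Zphi}
Z(\varphi)=\sum_{0\neq\xi\in V}\varphi(\xi)\,Z_\xi .
\end{equation}
By Lemma \ref{lem:Z}(1), this is the scheme of nonzero special vectors $y$, weighted by $\varphi(y_\Sigma)$. So it is independent of $P_+$, and it glues to a divisor on $\Sht_K$ with complex coefficients. We put $[Z](\varphi)=[Z(\varphi)]-\varphi(0)[\omega]\in\Pic(\Sht_K)\otimes\CC$. These constructions commute with pullback to smaller levels.

Any $\varphi\in\cS(\VV)^K$ has the form $\varphi_\Sigma\otimes\mathbf 1_{L^\Sigma}$ once $\Sigma$ is big enough. We define $Z(\varphi)$ and $[Z](\varphi)$ on $\Sh_K$ by restricting those of $\varphi_\Sigma$. Over $\Sh_K$, a special vector has a realization $y_\A\in\VV$, well defined modulo $K$, and its weight in $Z(\varphi)$ is $\varphi(y_\A)$. So the definition is independent of $\Sigma$.

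The differential $Q(y)$ is $\sigma$-invariant. It is therefore locally constant on $Z_\xi$, and
\begin{equation}\label{eq:rational}
Q(y_\A)=Q(y)\in\Omega_F .
\end{equation}
The \emph{Heegner divisor} $Z(a,\varphi)$ is the part of $Z(\varphi)$ where $Q(y)=a$. Since $\Omega_F$ is discrete in $\Omega_\A$, it vanishes for all but finitely many $a$.

\section{The Borcherds lift}\label{s:lift}

We now construct the theta constants and prove the implication $(1)\Rightarrow(2)$ of Theorem \ref{thm:main}.

\subsection{Theta constants}
Let $\Lambda\subset\VV$ be a compact open $k$-subspace of volume $1$; it need not be a lattice. Assume for now that $K$ stabilizes $\Lambda$, and enlarge $\Sigma$ so that $\Lambda=\Lambda_\Sigma\times L^\Sigma$.

\'Etale locally on $\Sht_K$, choose a large $P_+$ with $P_-\subset\Lambda_\Sigma\subset P_+$. As $P_-$ has volume $q^{-r}$, the subspace $W=\Lambda_\Sigma/P_-$ of $V$ has dimension $r$. The $(q-1)$-st tensor power of a $k$-line is canonically trivial. So by Proposition \ref{prop:kappa},
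\[
\Theta_\Lambda:=(\kappa^*\Delta_W)^{q-1}\quad\text{is a section of}\quad(\det U)^{1-q}=\det U\otimes(\det\sigma^*U)^{-1}\cong\omega^2 .
\]
Replacing $P_+$ by a bigger lattice $P_+'$ extends $U$, $\sigma^*U$, $U^\flat$ and $V/W$ by the same constant quotient $P_+'/P_+$, and does not change this section. Hence the local sections glue to $\Theta_\Lambda\in H^0(\Sht_K,\omega^2)$.

\begin{thm}\label{thm:theta}
We have $\dv\Theta_\Lambda=Z(\mathbf 1_\Lambda)+Z(\mathbf 1_{\Lambda^\perp})$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:Z}(2), we may pull back Proposition \ref{prop:ding} along $\kappa$. The hyperplanes containing $W$ are the $\xi^\perp$ for nonzero $\xi\in W^\perp=\Lambda_\Sigma^\perp/P_-$. Each line has $q-1$ nonzero vectors, so
\[
\dv\Theta_\Lambda=\sum_{0\neq\xi\in W}Z_\xi+\sum_{0\neq\xi\in W^\perp}Z_\xi .\qedhere
\]
\end{proof}

For general $K$, the orbit of $\Lambda$ is finite, and its members are all stabilized by an open normal subgroup $K'\subset K$. The product of their theta constants is invariant under $K/K'$, so it descends to $\Sh_K$. This defines the theta products of the Introduction.

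\subsection{The product formula}
Let $\varphi\in\cS(\VV)^K$, and put
\[
\varphi^+(y)=\frac1{q-1}\sum_{c\in k^\times}(\varphi+\wh\varphi)(cy).
\]
This function is $k^\times$-invariant and equal to its Fourier transform. Choose $K$-stable lattices $\Lambda_-\subsetneq\Lambda_+=\Lambda_-^\perp$ such that $\varphi^+$ comes from a function on $\Lambda_+/\Lambda_-$, and such that this quotient has even dimension $2r$. (Starting from $\Lambda_-=L$, one can take $\Lambda_-$ to be $L(-D)$ for a large divisor $D$. The dimension is even by Proposition \ref{prop:kappa} when $\Sh_K$ is nonempty, and otherwise there is nothing to prove.)

Let $\cG$ be the finite set of $k$-subspaces of volume $1$ between $\Lambda_-$ and $\Lambda_+$, and let $\Av$ denote the average over $\cG$. The proportions of $\Lambda\in\cG$ that contain a given line, or a given plane, of $\Lambda_+/\Lambda_-$ are
\[
p_1=\frac{q^r-1}{q^{2r}-1},\qquad p_2=p_1\cdot\frac{q^{r-1}-1}{q^{2r-1}-1}.
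\]
For $\Lambda\in\cG$, define
\begin{equation}\label{eq:mu}
I(\Lambda)=\sum_{\xi\in\Lambda/\Lambda_-}\varphi^+(\xi),\qquad
\mu(\Lambda)=\varphi^+(0)+\frac{I(\Lambda)-\Av(I)}{(q-1)(p_1-p_2)} .
\end{equation}

\begin{lemma}\label{lem:radon}
We have $\Av(\mu(\Lambda)\mathbf 1_\Lambda)=\varphi^+=\Av(\mu(\Lambda)\mathbf 1_{\Lambda^\perp})$.
\end{lemma}

\begin{proof}
The second equality is the Fourier transform of the first. For the first, let $\Phi$ be the difference of the two sides, viewed as a function on $\Lambda_+/\Lambda_-$. Since $\Av(\mu)=\varphi^+(0)$, we have $\Phi(0)=0$. For $\xi\neq0$, the $k^\times$-invariance of $\varphi^+$ gives
\[
\Av\bigl(I(\Lambda)\mathbf 1_\Lambda(\xi)\bigr)=p_1\varphi^+(0)+(q-1)(p_1-p_2)\varphi^+(\xi)+p_2\sum_{\xi'\neq0}\varphi^+(\xi').
\]
So $\Phi$ is constant away from $0$. Finally, $\sum_\xi\Phi(\xi)=q^r\varphi^+(0)-q^r\wh{\varphi^+}(0)=0$. Hence $\Phi=0$.
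\end{proof}

\begin{thm}\label{thm:product}
The formal product
\[
\Psi(\varphi)=\prod_{\Lambda\in\cG}\Theta_\Lambda^{\mu(\Lambda)/(2|\cG|)}
\]
is a theta product with complex exponents. It has weight $\varphi(0)+\wh\varphi(0)$ and divisor $Z(\varphi)+Z(\wh\varphi)$.
\end{thm}

\begin{proof}
The function $\mu$ is constant on $K$-orbits, and the weight is $\Av(\mu)=\varphi^+(0)$. By Theorem \ref{thm:theta} and Lemma \ref{lem:radon}, the divisor is $Z(\varphi^+)$. This equals $Z(\varphi+\wh\varphi)$, because $Z_{c\xi}=Z_\xi$ for $c\in k^\times$.
\end{proof}

\subsection{The Weil representation}\label{ss:weil}
Put $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. We use the following facts from \cite{We64}. For a quadratic space over $\A$ whose local Weil indices have product $\gamma=\pm1$, there is a representation of $\SL_2(F)$ on its Schwartz space such that
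\[
n(b)\varphi=\psi(bQ)\,\varphi,\qquad w\varphi=\gamma\,\wh\varphi .
\]
It is the restriction of a representation of the adelic metaplectic group, and it commutes with the orthogonal group. If $L_v$ is self-dual for $v\notin\Sigma$, then $\SL_2(\cO(X^\circ))$ preserves the subspace of functions $\varphi_\Sigma\otimes\mathbf 1_{L^\Sigma}$. For our incoherent space $\VV$ we have $\gamma=-1$.

\begin{prop}\label{prop:lift}
Suppose that $\varphi\in\cS(\VV)^K$ vanishes in $\cS(\VV)_{\SL_2(F)}$. Then $Z(\varphi)$ is the divisor of a theta product with complex exponents and weight $\varphi(0)$. In particular $[Z](\varphi)=0$. If $\varphi$ is $\Q$-valued, the exponents can be taken in $\Q$.
\end{prop}

\begin{proof}
The elements $w$ and $n(b)$ generate $\SL_2(F)$, so we can write
\[
\varphi=(1-w)\phi_0+\sum_j(1-n(b_j))\phi_j,\qquad b_j\in F.
\]
After averaging over $K$, we may assume that all the $\phi_j$ are $K$-invariant. The function $(1-n(b_j))\phi_j$ vanishes on $Q^{-1}(\Omega_F)$. By \eqref{eq:rational}, it contributes neither to $Z(\varphi)$ nor to $\varphi(0)$. Since $(1-w)\phi_0=\phi_0+\wh\phi_0$, the product $\Psi(\phi_0)$ has the required weight and divisor. For the last assertion, apply a $\Q$-linear retraction $\CC\to\Q$ to the exponents.
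\end{proof}

\subsubsection{Principal parts}\label{sss:pp}
For $b\in\A$, let $n(b)$ again denote multiplication by $\psi(bQ)$. The Fourier coefficients of an automorphic functional are
\[
f_a(\varphi)=\int_{F\backslash\A}f(n(b)\varphi)\,\psi(-ab)\,db,
\]
for the measure of total mass $1$. Choose a compact open subgroup $\fU\subset\Omega_\A$ with $\fU\cap\Omega_F=0$. Its annihilator $\fU^\perp\subset\A$ maps onto $F\backslash\A$, so the integral is also the average over $\fU^\perp$. This gives $f_a(\varphi)=f(\varphi\cdot\mathbf 1_{Q^{-1}(a+\fU)})$.

Given the data of Theorem \ref{thm:main}, put $\varphi=\sum_i\varphi_i\cdot\mathbf 1_{Q^{-1}(a_i+\fU)}$. Using \eqref{eq:rational}, we find
\begin{equation}\label{eq:dictionary}
Z(\varphi)=D,\qquad\varphi(0)=e,\qquad f(\varphi)=\sum_if_{a_i}(\varphi_i).
\end{equation}
Thus condition (1) says that $\varphi$ vanishes in $\cS(\VV)_{\SL_2(F)}$, and condition (3) implies that $[Z](\varphi)=0$. Proposition \ref{prop:lift} now gives the implication $(1)\Rightarrow(2)$ and the first assertion of Theorem \ref{thm:pic}. The implication $(2)\Rightarrow(3)$ is trivial.

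\section{Coinvariants of the Weil representation}\label{s:coinv}

This section involves no geometry. Its goal is Proposition \ref{prop:separate}, which says that certain theta series detect every nonzero coinvariant.

\subsection{The mixed model}
Let $H=\cO_X^2\oplus\Omega^2$, with the quadratic form $Q(a,\eta)=a\cdot\eta=a_1\eta_1+a_2\eta_2$. We write $H_v$, $H_\Sigma$ and $H_\A$ for the associated spaces over $F_v$, $F_\Sigma$ and $\A$. Let $Y$ be the space of $2\times2$ matrices. We identify Schwartz functions on $H$ and on $Y$ by the partial Fourier transform
\[
\varphi^\natural(y)=\int\varphi(a,\eta)\,\psi(b\cdot\eta)\,d\eta,\qquad y=\begin{pmatrix}a_1&b_1\\a_2&b_2\end{pmatrix}.
\]
For $\alpha\in\GL_2$ and a differential $c$, let $m(\alpha)$ and $z(c)$ be the isometries of $H$ that act on functions by
\[
m(\alpha)\varphi(a,\eta)=\varphi(\alpha^{-1}a,{}^t\alpha\,\eta),\qquad z(c)\varphi(a,\eta)=\varphi(a,\eta_1+ca_2,\eta_2-ca_1).
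\]
A change of variables gives
\begin{equation}\label{eq:mixed}
(m(\alpha)\varphi)^\natural(y)=|\det\alpha|^{-1}\varphi^\natural(\alpha^{-1}y),\qquad(z(c)\varphi)^\natural(y)=\psi(c\det y)\,\varphi^\natural(y).
\end{equation}
Checking on $n(b)$ and $w$ shows that the Weil representation becomes right translation: $(g\varphi)^\natural(y)=\varphi^\natural(yg)$ for $g\in\SL_2$.

\subsection{A density lemma}
Let $G=\SL_2(F_v)$, and let $\pi$ be any smooth representation of $G$. We view elements of $\cS(Y(F_v))\otimes\pi$ as $\pi$-valued functions. For invertible $y$ the orbit $yG$ is closed, so the orbital integral
\[
O_y(\varphi)=\int_G\pi(g)\varphi(yg)\,dg\ \in\ \pi
\]
is defined. It factors through the $G$-coinvariants.

\begin{lemma}\label{lem:density}
Let $\varphi\in(\cS(Y(F_v))\otimes\pi)_G$. If $O_y(h\varphi)=0$ for all $y\in\GL_2(F_v)$ and all $h\in\Or(H_v)$, then $\varphi=0$.
\end{lemma}

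The translates by $h$ are needed, already when $\pi$ is trivial. The proof plays two homogeneity degrees against each other, a device familiar from the study of invariant distributions through the Weil representation.

\begin{proof}
Write $Y=Y(F_v)$, and let $Y_i\subset Y$ be the set of matrices of rank $i$. For a $G$-stable locally closed $Y'\subset Y$, put $C(Y')=(\cS(Y')\otimes\pi)_G$. Let $\cN\subset C(Y)$ be the space of elements that satisfy the hypothesis. It is stable under $\Or(H_v)$.

As a $G$-space, $Y_2$ is $F_v^\times\times G$. So orbital integrals identify $C(Y_2)$ with $\cS(F_v^\times)\otimes\pi$. Consequently,
\begin{equation}\label{eq:open}
\text{an element of $\cN$ that lies in the image of $C(Y_2)$ is zero.}
\end{equation}

The function $1-\psi(c\det y)$ vanishes near the singular matrices. By \eqref{eq:mixed} and \eqref{eq:open}, every $z(c)$ acts trivially on $\cN$. So does the normal subgroup of $\Or(H_v)$ that these elements generate. To describe this subgroup, identify $H_v$ with $F_v^2\otimes F_v^2$, so that the $z(c)$ form a unipotent subgroup of the first factor of $\SL_2\times\SL_2$. Their conjugates generate that factor, and an element of $\Or(H_v)$ exchanges the two factors. The first factor contains $m(t)$ for scalars $t$, and the second is $m(\SL_2(F_v))$. All these elements therefore act trivially on $\cN$.

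Fix $t\in F_v^\times$ with $|t|\neq1$, and let $s$ be the operator on functions induced by $y\mapsto ty$. By \eqref{eq:mixed}, any $\varphi\in\cN$ satisfies
\begin{equation}\label{eq:two}
s\varphi=|t|^{-2}\varphi,\qquad m(\alpha)\varphi=\varphi\quad(\alpha\in\SL_2(F_v)).
\end{equation}
The operator $s-1$ maps $\cS(Y)$ into $\cS(Y-\{0\})$. Let $\varphi'\in C(Y-\{0\})$ be the image of $\varphi$ under it, and let $\varphi_1\in C(Y_1)$ be the restriction of $\varphi'$. The map $\varphi\mapsto\varphi_1$ commutes with $s$ and the $m(\alpha)$, so $\varphi_1$ also satisfies \eqref{eq:two}.

The column space is a $G$-invariant map $Y_1\to\PP^1(F_v)$. It makes $C(Y_1)$ a module over the locally constant functions on $\PP^1(F_v)$. The stalk at a line $\lambda$ is $C(Y_\lambda)$, where $Y_\lambda$ is the fiber over $\lambda$. Choose $\alpha\in\SL_2(F_v)$ such that $\alpha^{-1}$ acts on $\lambda$ by $t$. Then $m(\alpha)$ and $s$ induce the same operator on $C(Y_\lambda)$. By \eqref{eq:two}, the stalk of $\varphi_1$ at $\lambda$ vanishes. This holds for all $\lambda$, so $\varphi_1=0$.

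Since coinvariants are right exact, $\varphi'$ comes from $C(Y_2)$. Its image in $C(Y)$ is $(|t|^{-2}-1)\varphi$. Hence $\varphi=0$ by \eqref{eq:open}.
\end{proof}

\begin{cor}\label{cor:density}
Let $\Gamma\subset G_\Sigma:=\SL_2(F_\Sigma)$ be a discrete subgroup, and let $\cW$ be a representation of $\Gamma$. Suppose that $\varphi\in\cS(H_\Sigma)\otimes\cW$ satisfies
\[
\sum_{\gamma\in\Gamma}\gamma\cdot(h\varphi)^\natural(y\gamma)=0\qquad\text{for all }y\in\GL_2(F_\Sigma)\text{ and }h\in\Or(H_\Sigma).
\]
Then $\varphi$ vanishes in $(\cS(H_\Sigma)\otimes\cW)_\Gamma$.
\end{cor}

\begin{proof}
Lemma \ref{lem:density} extends to $G_\Sigma$ and any smooth representation $\Pi$ of it, by induction on $|\Sigma|$. For the inductive step, apply the lemma at one place $v$ with $\pi=(\cS(Y(F_{\Sigma-v}))\otimes\Pi)_{G_{\Sigma-v}}$.

Now let $\Pi$ be the compact induction of $\cW$. It consists of the locally constant functions $f\colon G_\Sigma\to\cW$ with $f(\gamma g)=\gamma f(g)$ and compact support modulo $\Gamma$. Shapiro's lemma gives an $\Or(H_\Sigma)$-equivariant isomorphism
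\[
(\cS(Y(F_\Sigma))\otimes\Pi)_{G_\Sigma}\xrightarrow{\ \sim\ }(\cS(Y(F_\Sigma))\otimes\cW)_\Gamma,\qquad\Phi\mapsto\int_{\Gamma\backslash G_\Sigma}[\,y\mapsto\Phi(yg)(g)\,]\,dg .
\]
The value of $O_y(\Phi)$ at $g_0$ is $\int_{G_\Sigma}\Phi(yg_0^{-1}g)(g)\,dg$. This is the sum over $\Gamma$ in the statement, formed at $yg_0^{-1}$ for the image of $\Phi$. The corollary follows.
\end{proof}

\subsection{Theta series detect coinvariants}\label{ss:separate}
Suppose that $\VV=\VV_0\oplus H_\A$. Suppose also that for $v\notin\Sigma$, the lattice $L_v$ is the sum of a self-dual lattice $L_{0,v}$ and the completion of $H$. Put $R=\cO(X^\circ)$ and $\Gamma=\SL_2(R)$, a discrete subgroup of $G_\Sigma$.

By \S\ref{ss:weil}, $\Gamma$ acts on $\cW:=\cS(\VV_{0,\Sigma})$ and on $\cS(\VV_\Sigma)=\cS(H_\Sigma)\otimes\cW$. The formulas for $n(b)$ and $w$ show that the second action is the tensor product action:
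\[
(\gamma\varphi)^\natural(y)=\gamma\cdot\varphi^\natural(y\gamma).
\]

\begin{prop}\label{prop:separate}
Let $\delta_0$ be a nonzero $\Gamma$-invariant linear form on $\cW$. For $\varphi\in\cS(\VV_\Sigma)$, put
\begin{equation}\label{eq:delta}
\delta(\varphi)=\sum_{\xi\in H(X^\circ)}\delta_0\bigl(\varphi(\,\cdot\,,\xi)\bigr).
\end{equation}
If $\delta(h\varphi)=0$ for all $h\in\Or(\VV_\Sigma)$, then $\varphi$ vanishes in $\cS(\VV_\Sigma)_\Gamma$.
\end{prop}

\begin{proof}
The annihilator of $\Omega(X^\circ)$ in $F_\Sigma$ is $R$. By Poisson summation in $\eta$, the form $\delta(\varphi)$ is a fixed nonzero multiple of the finite sum $\sum_{y\in Y(R)}\delta_0(\varphi^\natural(y))$.

For a row vector $\beta=(\beta_1,\beta_2)\in\VV_{0,\Sigma}^2$, write $\beta a=a_1\beta_1+a_2\beta_2$. Let $u(\beta)\in\Or(\VV_\Sigma)$ be the Eichler transformation that acts on functions by
\[
u(\beta)\varphi(\xi,a,\eta)=\varphi\bigl(\xi+\beta a,\ a,\ \eta-(\beta,\xi)-\tfrac12(\beta,\beta a)\bigr),\qquad\xi\in\VV_{0,\Sigma}.
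\]
Then $(u(\beta)\varphi)^\natural(y)=\rho(\beta y)\varphi^\natural(y)$, where $\rho$ is the Schr\"odinger representation on $\cW$:
\[
\rho(\beta)\phi(\xi)=\psi\bigl((\beta_2,\xi)+\tfrac12(\beta_2,\beta_1)\bigr)\,\phi(\xi+\beta_1).
\]
Since $u(\beta)$ commutes with $\Gamma$, we have $\rho(\beta\gamma)=\gamma^{-1}\rho(\beta)\gamma$ for $\gamma\in\Gamma$.

Fix $h$, and put $\Phi=(h\varphi)^\natural$. The hypothesis, applied to $z(c)u(\beta)h$, gives
\[
\sum_{y\in Y(R)}\psi(c\det y)\,\delta_0\bigl(\rho(\beta y)\Phi(y)\bigr)=0
\]
for all $c$ and $\beta$. By linear independence of characters in $c$, the terms with $\det y=1$ sum to zero. As $\delta_0$ is $\Gamma$-invariant, this says that
\[
\delta_0\Bigl(\rho(\beta)\sum_{\gamma\in\Gamma}\gamma\cdot\Phi(\gamma)\Bigr)=0\qquad\text{for all }\beta .
\]
The Schr\"odinger representation is irreducible and $\delta_0\neq0$. Hence $\sum_\gamma\gamma\cdot\Phi(\gamma)=0$. Replacing $h$ by $m(y^{-1})h$ gives $\sum_\gamma\gamma\cdot\Phi(y\gamma)=0$ for every $y\in\GL_2(F_\Sigma)$. We conclude by Corollary \ref{cor:density}.
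\end{proof}

\section{Proof of the converse theorem}\label{s:converse}

Assume that $n\geq9$. We will realize the linear form \eqref{eq:delta} as the degree of $[Z]$ on a complete curve.

Each $\VV_v$ splits off two hyperbolic planes, and so does each self-dual $L_v$. Hence $\VV=\VV_0\oplus H_\A$, where $\VV_0$ is incoherent of rank $n-4\geq5$. We choose the splitting so that $L_v$ decomposes as in \S\ref{ss:separate} for all $v\notin\Sigma$. This remains true when $\Sigma$ is enlarged. Complete the $L_{0,v}$ to an integral lattice $L_0\subset\VV_0$.

\subsection{A rational curve of shtukas}
The following curve is the analogue of the smallest positive-dimensional stratum in the supersingular locus of an orthogonal Shimura variety \cite{HP17}.

\begin{prop}\label{prop:curve}
Let $\fp\notin\Sigma$ be a place of degree $d$, and let $C=\PP^1_{\bar k}$. There is a framed orthogonal shtuka $M_0$ over $C$ for the space $\VV_0$, with constant leg above $\fp$, such that $T_v(M_0)\cong L_{0,v}$ for all $v\neq\fp$ and $\deg\omega=q^d-1$.
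\end{prop}

\begin{proof}
Since $L_{0,\fp}$ has rank at least $5$, we can write $L_{0,\fp}=E\oplus E'$, where $E$ is self-dual of rank $4$ with non-split reduction. Let $E(\varpi)$ be $E$ with its form multiplied by a uniformizer. The quadratic spaces spanned by $E$ and $E(\varpi)$ have the same determinant and are not isometric. So $E(\varpi)\oplus E'$ spans the space with the same determinant as $\VV_{0,\fp}$ and the opposite Hasse invariant.

Because $\VV_0$ is incoherent, this change at $\fp$ yields the localizations of a quadratic space over $F$ \cite[72:1]{OM}. Hence there is a vector bundle $N$ on $X$ with an $\Omega$-valued form, whose completions are $E(\varpi)\oplus E'$ at $\fp$ and $L_{0,v}$ elsewhere. Let $N^+\supset N$ be obtained by passing to the dual lattice at $\fp$. Then $N^+/N$ is a non-split quadratic space of dimension $4$ over the residue field of $\fp$. Write
\[
(N^+/N)\otimes_k\bar k=\bigoplus_{i\in\Z/d}D_i ,
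\]
where the $D_i$ are supported at the points $x_i$ above $\fp$, and $\sigma^*$ takes $D_i$ to $D_{i+1}$.

The isotropic planes in $D_0$ form two families, each a projective line. Let $C$ be one of them. Its universal plane $\cL\subset D_0\otimes\cO_C$ has degree $-2$. Define $M_0\subset N^+\boxtimes\cO_C$ to be the preimage of $\bigoplus_{i=0}^{d-1}\sigma^{i*}\cL$. It is self-dual over $X^\circ$, and its Tate modules away from $\fp$ are the completions of $N$.

The bundle $\sigma^*M_0$ is the preimage of $\bigoplus_{i=1}^{d}\sigma^{i*}\cL$. It differs from $M_0$ only at $x_0$, where $\cL$ is replaced by $\sigma^{d*}\cL$. As $N^+/N$ is non-split, these two planes belong to opposite families. They therefore meet in exactly a line at every point of $C$. So $M_0$ is an orthogonal shtuka with leg $x_0$. By \eqref{eq:dual}, we have $\omega^2\cong\det\cL\otimes(\det\sigma^{d*}\cL)^{-1}$, which has degree $2q^d-2$.
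\end{proof}

\subsection{Calculation of degrees}
Let $M=M_0\oplus(H\boxtimes\cO_C)$. Its rational Tate module at $\Sigma$ is identified with $\VV_\Sigma$. By \S\ref{sss:tate} and Remark \ref{rem:onev}, for each $h\in\Or(\VV_\Sigma)$ the shtuka $M_{hL_\Sigma}$, framed by $h$, defines a map
\[
j_h\colon C\to\Sht_K .
\]
These maps exist compatibly for all $K_\Sigma$. In the same way, $M_0$ defines compatible maps $j_0$ to the moduli stacks attached to $\VV_0$. Define linear forms on $\cS(\VV_{0,\Sigma})$ and $\cS(\VV_\Sigma)$ by
\[
\delta_0(\phi)=\deg j_0^*[Z](\phi),\qquad\delta(\varphi)=\deg j_1^*[Z](\varphi).
\]
Hecke translation by $h$ changes neither $\omega$ nor the special vectors, and it replaces $y_\Sigma$ by $h^{-1}y_\Sigma$. Therefore
\begin{equation}\label{eq:hecke}
\deg j_h^*[Z](\varphi)=\delta(h\varphi).
\end{equation}

\begin{lemma}\label{lem:vertical}
If a class in $\Pic(\Sht_K)\otimes\CC$ vanishes on $\Sh_K$, then it has degree zero on $C$ under each $j_h$. The same holds for $j_0$.
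\end{lemma}

\begin{proof}
It suffices to treat a line bundle that is trivial on $\Sh_K$. Restrict it to a quasi-compact open substack containing the image of $C$. There it comes from a finite combination of irreducible components of closed fibers. The fibers are smooth by Lemma \ref{lem:smooth}. So each such component either misses the image of $C$, or agrees near that image with the whole fiber over $\fp$. In both cases its line bundle is trivial on $C$.
\end{proof}

\begin{lemma}\label{lem:delta0}
The linear form $\delta_0$ is nonzero and $\Gamma$-invariant.
\end{lemma}

\begin{proof}
Let $P_+$ be large for $M_0$. Largeness is an open condition, so by \eqref{eq:Zphi} the divisor $Z(\mathbf 1_{P_-})$ is zero near the image of $C$. Hence $\delta_0(\mathbf 1_{P_-})=-\deg\omega\neq0$.

For $\gamma\in\Gamma$, Proposition \ref{prop:lift} applied to $\VV_0$ shows that $[Z](\gamma\phi-\phi)$ vanishes on the generic fiber. Lemma \ref{lem:vertical} then gives $\delta_0(\gamma\phi)=\delta_0(\phi)$.
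\end{proof}

\begin{lemma}\label{lem:delta}
The linear forms $\delta$ and $\delta_0$ are related by \eqref{eq:delta}.
\end{lemma}

\begin{proof}
Given $\varphi$, choose a large lattice $P_+=P_{0,+}\oplus P_{1,+}\subset\VV_{0,\Sigma}\oplus H_\Sigma$ as in \eqref{eq:Zphi}. Shrink the level so that it acts trivially on $V=V_0\oplus V_1$. Over $C$ we have $U=U_0\oplus(U_1\otimes\cO_C)$, where $U_1=H(X^\circ)\cap P_{1,+}$ is a $k$-subspace of $V_1$. Thus $\kappa$ factors through the embedding
\[
i\colon\cT(V_0,r_0)\to\cT(V,r),\qquad U_0\mapsto U_0\oplus U_1 .
\]
For a nonzero $\xi=(\xi_0,\xi_1)\in V$ there are three cases.
\begin{itemize}
\item If $\xi_1\notin U_1$, then $i^{-1}(\cT_{k\xi})$ is empty.
\item If $\xi_1\in U_1$ and $\xi_0\neq0$, then $i^{-1}(\cT_{k\xi})=\cT_{k\xi_0}$ as divisors.
\item If $\xi_1\in U_1$ and $\xi_0=0$, then $i$ maps into $\cT_{k\xi}$. By Lemma \ref{lem:toy}(3) and Proposition \ref{prop:kappa}, the line bundle $\cO(\cT_{k\xi})$ pulls back to $\omega^{-1}$ on $C$.
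\end{itemize}
The term $-\varphi(0)[\omega]$ in $[Z](\varphi)$ supplies the missing case $\xi=0$. Adding up, we get
\[
j_1^*[Z](\varphi)=\sum_{\xi_1\in U_1}j_0^*[Z]\bigl(\varphi(\,\cdot\,,\xi_1)\bigr).
\]
Taking degrees proves the lemma.
\end{proof}

\subsection{Conclusion of the proofs of Theorems \ref{thm:main} and \ref{thm:pic}}
Let $\varphi\in\cS(\VV)^K$ satisfy $[Z](\varphi)=0$ in $\Pic(\Sh_K)\otimes\CC$. Enlarge $\Sigma$ so that $\varphi=\varphi_\Sigma\otimes\mathbf 1_{L^\Sigma}$, and then choose $\fp\notin\Sigma$. By Lemma \ref{lem:vertical} and \eqref{eq:hecke},
\[
\delta(h\varphi_\Sigma)=0\qquad\text{for all }h\in\Or(\VV_\Sigma).
\]
Lemmas \ref{lem:delta0} and \ref{lem:delta} show that Proposition \ref{prop:separate} applies. So $\varphi_\Sigma$ is a finite sum of functions $\gamma\phi-\phi$ with $\gamma\in\Gamma$. Tensoring with $\mathbf 1_{L^\Sigma}$ and averaging over $K$, we see that $\varphi$ vanishes in $(\cS(\VV)^K)_{\SL_2(F)}$. This proves the injectivity in Theorem \ref{thm:pic}.

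Applied to the function $\varphi$ of \S\ref{sss:pp}, this gives the implication $(3)\Rightarrow(1)$ of Theorem \ref{thm:main}, by \eqref{eq:dictionary}. The other assertions of both theorems were proved in \S\ref{sss:pp}. \qed

\end{document}
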